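# On Hamilton Decompositions of Sparse Expanders and the Laplacian Eigenratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $C$ such that the edges of every $(n,d,\lambda)$-graph with $d\ge C\lambda$ can be partitioned into Hamilton cycles and at most one perfect matching. Under the same condition, every $(n,d,\lambda)$-digraph decomposes into directed Hamilton cycles. The degree may be bounded, and no assumption is made on the girth. As a consequence, we determine exactly the maximum number of edge-disjoint Hamilton cycles in every graph whose Laplacian eigenratio is close enough to $1$. This strengthens the theorem of Ma, Tang, Wang and Zheng, conjectured by Gu, that such a graph has one Hamilton cycle.

## 1 Introduction

Graphs are finite and simple. Digraphs have no loops or repeated arcs, but may contain two opposite arcs. We write $0=\lambda_1(G)\le\dots\le\lambda_n(G)$ for the Laplacian eigenvalues of a graph $G$, and $J$ for an all-ones matrix. An *$(n,d,\lambda)$-graph* is a $d$-regular graph on $n$ vertices, with $d\ge1$, whose adjacency matrix satisfies $\|A-\frac dnJ\|\le\lambda$. An *$(n,d,\lambda)$-digraph* is defined in the same way, with all in- and outdegrees equal to $d$. A *Hamilton decomposition* is a partition of the edges into Hamilton cycles, which are directed in the case of a digraph.

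The study of Hamilton decompositions goes back to Walecki, who found them in complete graphs of odd order. Kim and Wormald [16] found them in random regular graphs of fixed even degree. For dense graphs, Kühn and Osthus [19] showed that expansion suffices, and thereby proved Kelly's conjecture for large tournaments. Their theorem covers $(n,d,\lambda)$-graphs of degree linear in $n$.

In sparse expanders even one Hamilton cycle is hard to find. Krivelevich and Sudakov [17] conjectured that $d\ge C\lambda$ forces one, and Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov [7] proved this. Weaker spectral assumptions suffice when the degree is at least polylogarithmic, by work of Bradač and Janzer [3] and Müyesser [22]. The result closest to ours is due to Draganić, Kim, Lee, Munhá Correia, Pavez-Signé and Sudakov [5]. They showed that $d\ge C(\varepsilon)\lambda$ gives $(1/2-\varepsilon)d$ edge-disjoint Hamilton cycles, and a cover of the edges by $(1/2+\varepsilon)d$ Hamilton cycles. Exact decompositions into perfect matchings were obtained by Ferber and Jain [9] under the stronger assumption $\lambda\le d^{1-\varepsilon}$.

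### 1.1 Hamilton decompositions and our results

We show that the hypothesis of the Krivelevich–Sudakov conjecture already forces an exact decomposition. We prove this first for digraphs.

**Theorem 1.1.** *There is an absolute constant $C$ such that every $(n,d,\lambda)$-digraph with $d\ge C\lambda$ has a Hamilton decomposition.*

**Theorem 1.2.** *There is an absolute constant $C$ such that the edges of every $(n,d,\lambda)$-graph with $d\ge C\lambda$ can be partitioned into $\lfloor d/2\rfloor$ Hamilton cycles and, if $d$ is odd, one perfect matching.*

In particular, this applies to all non-bipartite Ramanujan graphs whose degree exceeds an absolute constant. For even $n$ it also yields a $1$-factorization under the condition $d\ge C\lambda$.

### 1.2 The Laplacian eigenratio

Gu [11] conjectured that a graph is Hamiltonian once its *Laplacian eigenratio* $\lambda_2/\lambda_n$ exceeds some absolute constant $c<1$. Ma, Tang, Wang and Zheng [21] deduced this from [7], and asked which other global properties the eigenratio governs.

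Let $r(G)$ be the largest even degree of a regular spanning subgraph of $G$. No graph has more than $r(G)/2$ edge-disjoint Hamilton cycles. A large eigenratio guarantees that this bound is attained.

**Theorem 1.3.** *There is an absolute constant $c<1$ such that every graph $G$ on $n\ge3$ vertices with $\lambda_2(G)/\lambda_n(G)\ge c$ has $r(G)/2$ edge-disjoint Hamilton cycles. Moreover, $r(G)\ge\max\{2,\,0.99\Delta(G)-1\}$.*

### 1.3 Proof ideas and paper organization

We regard a Hamilton decomposition as a colouring of the arcs, and treat all colours at once. Each colour receives a chain of switches that can merge all cycles of that colour which meet it. A switch is built on three paths with common ends, so that it changes the cycle structure of one colour only. The colours are also paired, and each pair shares many short alternating cycles. Flipping these at random makes a monochromatic path behave like a random walk, which soon reaches the chain. The main difficulty is to colour *every* remaining arc without spoiling this behaviour. For this we prove an exact decomposition lemma that avoids prescribed conflicts.

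Several ingredients have precedents. The local lemma over connected sets is from Bilu and Linial [2], and Kun [20] used the local lemma to find spanning subgraphs of large girth in expanders. Random edge-colourings corrected to exact ones appear in Keevash [15] and Jain and Pham [14]. Our embedding method is that of Feldman, Friedman and Pippenger [8], with the roll-back step used in [6]. Switches made from a cycle with connecting paths appear in [13]. We do not use [5], [7] or [19].

Section 2 collects tools. Section 3 reduces Theorem 1.1 to layered digraphs of large girth, which are handled in Section 4. Section 5 proves Theorems 1.2 and 1.3.

## 2 Preparation

Throughout, $h=10^6$, and $C$ denotes absolute constants that may change from line to line. Distances and girth in a digraph refer to the underlying multigraph.

We identify a digraph with a bipartite graph having one *row* and one *column* for each vertex, where the arc $uv$ joins the row of $u$ to the column of $v$. Perfect matchings then correspond to spanning unions of disjoint directed cycles. A *line* is a row or a column. A matrix with absolute line sums at most $s$ has norm at most $s$.

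**Definition 2.1.** A bipartite graph $B$ with rows $X$ and columns $Y$ is a *$(k,\varepsilon)$-expander* if all its degrees are $(1\pm\varepsilon)k$ and $\|B-kJ/\sqrt{|X||Y|}\|\le\varepsilon k$.

For $S\subseteq X$ and $T\subseteq Y$ we then have
$$e(S,T)=\frac{k|S||T|}{\sqrt{|X||Y|}}\pm\varepsilon k\sqrt{|S||T|}.\tag{2.1}$$
Changing at most $\theta k$ edges at each line gives a $(k,\varepsilon+\theta)$-expander.

We use the local lemma in the following form. Here $|E|$ is the number of variables on which an event $E$ depends.

**Lemma 2.2.** *Consider finitely many bad events, each depending on a nonempty set of independent variables, and let $0<\xi\le1/2$. Suppose that for each variable the* load *$\sum_E\Pr(E)e^{2\xi|E|}$, summed over the events depending on it, is at most $\xi$. Then with positive probability no bad event occurs.*

*Proof.* Apply the general local lemma [1] with $x_E=\Pr(E)e^{2\xi|E|}$, using $1-x\ge e^{-2x}$ for $x\le1/2$. ∎

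**Lemma 2.3.** *Fix $c_0>0$, let $D$ be large, and let $D^{c_0}\le K\le D$. Let $\Gamma$ be a graph of maximum degree at most $D$, with independent variables each belonging to one edge. Consider at most $D^2$ random $0/1$ matrices $M$ supported on the edges of $\Gamma$. Suppose that in each $M$ the entries $M_{uv},M_{vu}$ are determined by one variable belonging to $uv$, and that $\mathbb EM$ has line sums at most $K$. Then there is an outcome in which every $M-\mathbb EM$ has line sums within $\pm K^{0.6}$ and norm at most $K^{0.9}$. We may simultaneously avoid further events whose load, for $\xi=1/D$, is at most $1/(2D)$.*

*Proof.* Put $R=M-\mathbb EM$. We forbid a line sum of $R$ outside $\pm K^{0.6}$. We also forbid $|1_S^{\top}R1_T|>K^{0.6}s$ whenever $S\cup T$ is connected in $\Gamma$ and has size $s$. Count the first kind of event as having $s=1$.

By Bernstein's inequality, each event has probability at most $2\exp(-K^{0.2}s/C)$. It depends on at most $Ds$ variables, and each variable is involved in at most $CD^2(3eD)^s$ events of size $s$. So the load is at most $1/(2D)$, and Lemma 2.2 applies.

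Summing over the components of $S\cup T$, we obtain for all $S,T$
$$|1_S^{\top}R1_T|\le\min\{K^{0.6}(|S|+|T|),\ 3K|S|,\ 3K|T|\}.$$
For nonnegative unit vectors $x,y$, integrate this over the level sets $S=\{x>a\}$ and $T=\{y>b\}$. Use the second bound when $b<K^{-0.2}a$, the third when $a<K^{-0.2}b$, and the first otherwise. This gives $|x^{\top}Ry|\le4K^{0.8}$, and hence $\|R\|\le8K^{0.8}$. ∎

Call an integer function on the lines of a bipartite graph *balanced* if its sums over the rows and over the columns agree.

**Lemma 2.4.** *Let $B,B'$ be edge-disjoint $(k,10^{-3})$-expanders on the same rows and columns.*

*(a) If $b$ is balanced and $\beta\le b\le1.5\beta$ with $0<\beta\le k/10$, then $B$ has a subgraph with degree function $b$.*

*(b) If $f$ is balanced and $|f|\le s$ for an integer $1\le s\le k/200$, then we can exchange edges between $B$ and $B'$ so that the degrees of $B$ decrease by $f$. At most $46s$ edges at each line are moved.*

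*Proof.* (a) By max-flow min-cut we need $b(S)\le b(T)+e(S,Y\setminus T)$ for all $S\subseteq X$ and $T\subseteq Y$. This condition is symmetric in $S$ and $Y\setminus T$, so assume $|S|/|X|\le1-|T|/|Y|$. We may also assume $b(T)<b(S)$. Then $|T|<1.5|S|$, so $|T|\le0.61|Y|$. Now (2.1) gives $e(S,Y\setminus T)\ge0.3k|S|\ge b(S)$.

(b) Since $|X|/|Y|=1\pm0.003$, there is a balanced $b$ with values in $[20s,22s]$. Swap a subgraph of $B$ with degrees $b+f$ for a subgraph of $B'$ with degrees $b$. ∎

## 3 Exact decompositions into layered digraphs of large girth

### 3.1 Avoiding conflicts

Suppose that edges are to be distributed among pieces. A *conflict* is a nonempty set of pairs $(e,a)$ with distinct edges $e$. It is *realized* if each of these edges $e$ is placed in the corresponding piece $a$.

**Lemma 3.1.** *Fix $c_0>0$. Let $D$ be large, $t=2^r\ge2$, $K=D/t\ge D^{c_0}$ and $\varepsilon\le10^{-4}$. Let $B$ be a disjoint union of bipartite graphs, called blocks. Suppose that each block is a $D'$-regular $(D',\varepsilon)$-expander for some $D'\in[D/2,D]$. In each block fix integers $K_1,\dots,K_t$ that differ by at most one and have sum $D'$. Suppose that a family of conflicts $F$ satisfies*
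$$\sum_{F\ni(e,a)}(K^3/D)^{|F|-1}\le K^{-3}\quad\text{for all }(e,a).\tag{3.1}$$
*Then $B$ can be partitioned into $t$ pieces so that no conflict is realized, and in each block piece $a$ is a $K_a$-regular $(K_a,\varepsilon+K^{-1/12})$-expander.*

*Proof.* Index the pieces by the vertices of the cube $\{0,1\}^r$, and let $\kappa$ range over its $tr/2$ edges.

**Lists.** Put each edge of $B$ into each graph $L_\kappa$ independently with probability $p=\min\{1,K^2/D\}$. We apply Lemma 2.3, with $pD$ in place of $K$, and avoid two further kinds of events.

The first is that some edge does not lie in $(1\pm K^{-1/3})ptr/2$ of the graphs $L_\kappa$. This event depends on at most $D$ variables and has probability at most $2\exp(-K^{1/3}/C)$.

The second consists of a conflict $F$ and a choice of $\kappa\ni a$ for each $(e,a)\in F$, and occurs if $e\in L_\kappa$ for all these choices. There are $r^{|F|}$ such events for $F$, each of probability $p^{|F|}$. By (3.1) their load is at most $3pK^{-3}\le3/(KD)$.

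Thus we may fix the $L_\kappa$ so that in each block they are $(pD',\varepsilon+2K^{-0.1})$-expanders. No conflict will be realized provided that each piece $a$ lies in $\bigcup_{\kappa\ni a}L_\kappa$.

**An approximate partition.** Each edge $e$ chooses uniformly a pair $(\kappa,a)$ with $e\in L_\kappa$ and $a\in\kappa$. Let $M_{\kappa,a}$ consist of the edges choosing $(\kappa,a)$. Entrywise,
$$\mathbb EM_{\kappa,a}=(1\pm2K^{-1/3})L_\kappa/(ptr).$$
By Lemma 2.3 we may assume that in each block $M_{\kappa,a}$ is a $(D'/(tr),\varepsilon+K^{-1/11})$-expander with degrees $D'/(tr)\pm3K^{2/3}$. Take $\bigcup_{\kappa\ni a}M_{\kappa,a}$ as piece $a$.

**Correcting the degrees.** Work in one block. Let $e_a(x)$ be the degree of the line $x$ in piece $a$, minus $K_a$. Each $e_a$ is balanced, $|e_a|\le K^{0.7}$, and $\sum_ae_a=0$.

We process the coordinates $i=1,\dots,r$. Before step $i$, the functions $e_a$ will sum to zero over each subcube obtained by fixing the first $i-1$ coordinates. Fix such a subcube, and consider its edges $\{a,a'\}$ in direction $i$, where $a_i=0$. Form the table of numbers $\pm(e_a(x)-e_{a'}(x))/2$, indexed by these edges and by the lines $x$. The sign is $+$ for rows and $-$ for columns.

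For a fixed cube edge the entries sum to $0$. For a fixed $x$ they sum to the integer $\pm\sum_{a:a_i=0}e_a(x)$. By integrality of flows, we can round every entry up or down while preserving all these sums. Removing the signs gives a balanced function $f_\kappa$ for each $\kappa=\{a,a'\}$.

Use Lemma 2.4(b) on $M_{\kappa,a}$ and $M_{\kappa,a'}$ to decrease $e_a$ by $f_\kappa$ and increase $e_{a'}$ by $f_\kappa$. Now the errors sum to zero on both halves of the subcube, and their maximum has grown by at most $1$.

After $r$ steps all errors vanish. Each $\kappa$ was used once, and edges moved only between the two ends of a $\kappa$ whose list contains them. Each piece changed by at most $CrK^{0.7}$ edges at each line, so it has the stated expansion. ∎

### 3.2 Layers

**Definition 3.2.** A $k$-regular digraph on $n$ vertices is *$\varepsilon$-layered* if its rows and columns are partitioned into *blocks* $B_{i,j}$, with *layer* $i\in\mathbb Z_h$ and *lane* $j\in\mathbb Z_h$, as follows.

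1. Each arc joins a row and a column of the same block. Each block is a $(k,\varepsilon)$-expander with $(1\pm\varepsilon)n/h^2$ rows.
2. A vertex has *type* $(i,j,j')$ if its column is in $B_{i-1,j}$ and its row is in $B_{i,j'}$. Every vertex has a type, except for fewer than $h^3$ *exceptional* vertices. These are pairwise at distance at least $3$, and each has its row and its column in the same block.
3. Each line has $(1\pm\varepsilon)k/h$ neighbours of each of the $h$ types that occur on the opposite side of its block.

Thus a directed path advances by one layer at each non-exceptional vertex.

**Lemma 3.3.** *Let $D$ be large, and let $n$ be large in terms of $D$. Every $D$-regular $(D,D^{-1/14})$-expander digraph on $n$ vertices decomposes into spanning digraphs, each of which is $k$-regular and $k^{-1/40}$-layered for some $k\in[D^{0.9}/2,2D^{0.9}]$.*

*Proof.* Put $t=\lceil D^{0.1}\rceil$ and $H=h^2$. Choose $n\bmod h^3$ exceptional vertices pairwise at distance at least $3$. By the Hajnal–Szemerédi theorem [12], the other vertices split into bags of size $h^3$ whose members are pairwise at distance at least $3$.

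**Labellings.** For each $s\in\{1,\dots,t\}$ independently, give each bag a uniformly random bijection to the $h^3$ types, and put each exceptional vertex in a uniformly random block. This defines a partition $\mathcal P_s$ of the lines into blocks, each with equally many rows and columns.

An arc is *admissible* for $s$ if its row and column lie in one block of $\mathcal P_s$. Let $a(e)$ count the indices for which $e$ is admissible. A vertex and its neighbours have independent labels. Hence Chernoff's bound and the local lemma give labellings with the following properties.

* Every arc has $a(e)=(1\pm t^{-1/3})t/H$.
* For each line and each $s$, the sum of $1/a(e)$ over the incident arcs admissible for $s$ is $D/t\pm D^{0.6}$.
* For any three of the labellings, each line has $(1\pm D^{-1/3})D/h^9$ neighbours with each triple of types.

For the second property, note that by symmetry each incident arc contributes $(1-(1-1/H)^t)/t$ in expectation, given the labels of the line. By double counting, the third property shows that an intersection of blocks from $q\le3$ different partitions has $(1\pm CD^{-1/3})n/H^q$ rows, and likewise columns. Such an intersection therefore induces a $(D/H^q,CD^{-1/14})$-expander.

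**Classes.** Send each arc to a uniformly random class $s$ for which it is admissible. Each such choice has probability $(1\pm2t^{-1/3})H/t$. Apply Lemma 2.3, with $K=2D/t$, to the classes and to their restrictions to types and to intersections of two blocks. We obtain the following.

* Class $s$ has degrees $D/t\pm2D^{0.6}$, and satisfies conditions 1 and 3 of Definition 3.2 with error $CD^{-1/30}$.
* On the intersection of a block of $\mathcal P_s$ with a block of $\mathcal P_{s'}$, class $s$ is a $(D/(tH),CD^{-1/30})$-expander.

It remains to make the classes regular by moving $O(D^{0.7})$ arcs at each line. Changes of this size preserve the expansion and type counts just stated.

**Correcting the degrees.** Choose integers $k_s=D/t\pm1$ with sum $D$, and let $e_s$ be the degree function of class $s$ minus $k_s$. For a function $f$ on lines, let $f^{s}$ be the table of its sums over the blocks of $\mathcal P_s$, counting rows with sign $+$ and columns with sign $-$. Define $f^{s,s'}$ in the same way on intersections of blocks.

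We always have $e_s^s=0$ and $\sum_se_s=0$. If $f^{s,s'}=0$ and $|f|=O(D^{0.7})$, then Lemma 2.4(b) transfers $f$ from $e_s$ to $e_{s'}$, and all arcs remain admissible.

Suppose that integer tables $u(x,y)$, $v(x,z)$ and $w(y,z)$ have common one-variable marginals $m_1,m_2,m_3$ and common total $m_0$. Then they are the marginals of
$$u1_{z=0}+v1_{y=0}+w1_{x=0}-m_11_{y=z=0}-m_21_{x=z=0}-m_31_{x=y=0}+m_01_{x=y=z=0},$$
where $0$ denotes any fixed index. Spread each entry of this table evenly over the rows of the corresponding triple intersection. In this way, three consistent tables with entries at most $Mn$ are realized as $f^{1,2},f^{1,s},f^{2,s}$ by an integer function with $|f|\le CM+1$.

For $s=t,t-1,\dots,3$, choose $f$ with $f^{1,s}=0$ and $f^{2,s}=e_s^{2,s}$. For the third table take
$$f^{1,2}(x,y)=e_s^2(y)1_{x=0}\quad\text{if }s>3,\qquad f^{1,2}=-e_1^{1,2}\quad\text{if }s=3.$$
These tables are consistent; for $s=3$ this uses $e_1+e_2+e_3=0$. Transfer $f$ from $e_s$ to $e_1$, and transfer the remainder of $e_s$ to $e_2$. At the end $e_1=-e_2$ and $e_1^{1,2}=0$, so one more transfer makes all errors zero.

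The transfers for $s>3$ have size $O(D^{0.6})$, and the last three have size $O(D^{0.7})$, as required. ∎

### 3.3 Proof of Theorem 1.1

The following proposition is proved in Section 4.

**Proposition 3.4.** *Let $k$ be a large even integer, and let $n$ be large in terms of $k$. Every $k$-regular $k^{-1/50}$-layered digraph on $n$ vertices with girth at least $\log n/(10\log k)$ has a Hamilton decomposition.*

*Proof of Theorem 1.1, assuming Proposition 3.4.* Fix a large absolute constant $D_0$. The trace of $A-\frac dnJ$ is $-d$, and its rows have norm $\sqrt{d(1-d/n)}$. Hence $n\ge d/\lambda$ and $d\ge d/(2\lambda)$. By choosing the constant in the theorem large, we may assume that $d\ge D_0$, that $\lambda/d\le1/D_0$, and that $n$ is large in terms of $D_0$.

Apply Lemma 3.1 repeatedly, with $t=2$ and no conflicts, until all parts have degree in $[D_0,2D_0]$. The errors form a geometric series, so a part of degree $D$ is a $(D,\varepsilon)$-expander with $\varepsilon=D^{-1/13}$.

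To each part apply Lemma 3.1 with $D^{1/200}\le K\le2D^{1/200}$. As conflicts take the cycles of the underlying multigraph of length at most $\log n/(5\log K)$, with all arcs assigned to one piece. A product of $\ell-1$ factors $A/D$ or $A^{\top}/D$ has entries at most $\varepsilon^{\ell-1}+1/n$. So the sum in (3.1) is at most
$$\sum_{2\le\ell\le\log n/(5\log K)}(2K^3)^{\ell-1}(\varepsilon^{\ell-1}+1/n)\le4K^3\varepsilon+n^{-1/4}\le K^{-3}.$$
Now apply Lemma 3.3 to each piece. We have decomposed the digraph into $k$-regular $k^{-1/40}$-layered digraphs of girth at least $\log n/(6\log k)$, where each $k$ is large and at most $2D_0$.

If $k$ is even, Proposition 3.4 applies. If $k$ is odd, temporarily remove a perfect matching of rows to columns and apply the proposition, just to find one Hamilton cycle. Restore the matching, remove this cycle instead, and apply the proposition again. ∎

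## 4 Hamilton decompositions of layered digraphs

We prove Proposition 3.4 for a digraph $G$. Put
$$\varepsilon=k^{-1/50},\qquad\eta=\varepsilon^{1/10},\qquad g_0=\frac{\log n}{10\log k}.$$
We write $N$ for the number of rows of the block under discussion.

Group $k$ colours into pairs, and distribute the pairs as evenly as possible among $h$ *families*, indexed by $\mathbb Z_h$. The blocks *prescribed* for a colour of family $j$ are all blocks of layers $j,j+1,j+2$ and all blocks of lane $j$. Each block is prescribed for at most $5k/h$ colours.

In Sections 4.1–4.3 we reserve arcs for each colour in its prescribed blocks. Each colour accounts for at most one reserved arc at each line, so at most $5k/h$ arcs at a line are ever reserved.

Give each non-exceptional vertex a random *mark*. It is $0$ with probability $\eta$, and otherwise uniform in $\{1,\dots,10\}$. By the local lemma, we can fix the marks so that each line has within $1\%$ of the expected number of neighbours of each type and mark. By double counting, each side of each block has the corresponding proportions of marks.

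### 4.1 Kempe cycles

A cycle in a block has two proper colourings with a given pair of colours. We shall reserve such cycles for each pair, and call them its *Kempe cycles*. A set of vertices is *thin* if every ball of radius $r\ge1$ in $G$ contains at most $2^r\log^2k$ of them.

**Claim 1.** *There are arc-disjoint thin cycles, of lengths between $\log^3n$ and $\log^6n$, assigned to the pairs as follows. The cycles of a pair in family $j$ have no line in common and lie in layers $j$ and $j+1$.*

* *In each block of layer $j$ they use columns marked $1$–$5$ and rows marked $1$–$7$, and cover all but $\eta n$ of the columns marked $1$–$5$.*
* *In each block of layer $j+1$ they use rows marked $6$–$10$ and columns marked $4$–$10$, and cover all but $\eta n$ of the rows marked $6$–$10$.*

*Proof.* We choose the cycles greedily. The two layers are symmetric, so consider a block of layer $j$ in which a set $Y$ of at least $\eta n$ columns marked $1$–$5$ is uncovered. At least $0.15N$ rows marked $1$–$7$ are also uncovered. By (2.1), at least $0.1k|Y|$ unreserved arcs join these rows to $Y$. They contain a subgraph $B'$ of minimum degree at least $0.1\eta k$.

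By (2.1) again, a set of fewer than $\eta N/30$ lines on one side of $B'$ has at least twice as many neighbours in $B'$. So every ball of radius $\lceil\log_2n\rceil$ in $B'$ has at least $\eta N/30$ lines.

Run a non-backtracking random walk in $B'$ for $\lceil\log^5n\rceil$ steps, and put $r_0=(\log\log n)^2$. By the girth, from any state the position after $\lfloor g_0/3\rfloor$ further steps takes each value with probability at most $2^{-\lfloor g_0/3\rfloor}$. Balls of radius $2r_0$ in $G$ have size $n^{o(1)}$. Hence there is an outcome in which any two positions at least $g_0/3$ steps apart have distance more than $2r_0$ in $G$.

By the girth, a non-backtracking walk shorter than $g_0/3$ is a shortest path of $G$. So our walk is a path, and it meets each ball of radius $r\le r_0$ in at most $2r+1$ vertices.

Among $\lceil61/\eta\rceil$ equally spaced points of this path, two are joined in $B'$ by a path of length at most $2\lceil\log_2n\rceil$. Cut the short path at its intersections with the long path. One of the resulting segments joins two points at least $\log^3n$ apart along the long path, and closes a cycle of the required length.

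This segment splits into at most $C\log k$ paths shorter than $g_0/3$. So the cycle has at most $C(2r+1)\log k$ vertices in a ball of radius $r\le r_0$. For $r>r_0$, thinness follows from the length of the cycle. ∎

From each Kempe cycle choose one vertex whose column is on the cycle, and call it the *terminal* of the cycle. Degrees are bounded and the cycles are long, so a random choice and the local lemma make all terminals distinct and pairwise at distance at least $3$. The row of a terminal lies on no Kempe cycle of the same pair.

### 4.2 Switches

A *wire* is a directed path all of whose arcs receive one colour.

Take three internally disjoint paths $T_1,T_2,T_3$ between two rows of a block, with lengths congruent to $0,2,0$ modulo $4$. Take three colours $\alpha_1,\alpha_2,\alpha_3$ of one family, with indices modulo $3$. In state $0$, colour $T_s$ alternately $\alpha_s,\alpha_{s+1},\dots$, starting from the first of the two rows. In state $1$, interchange the two colours on each path.

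In the two states, colour $\alpha_s$ forms the two perfect matchings of the cycle $T_{s-1}\cup T_s$. Label this cycle by rows $x_1,\dots,x_q$ and columns $y_1,\dots,y_q$, so that the matchings are $\{x_iy_i\}$ and $\{x_iy_{i+1}\}$, with indices modulo $q$. Here $q$ is even for $s=1$ and odd for $s=2,3$. Add wires of colour $\alpha_s$ from $y_i$ to $x_{i+1}$, for $i\le q-1$ if $q$ is odd and for $i\le q-2$ if $q$ is even. The result is a *switch for $\alpha_1$*.

In state $0$ a path of colour $\alpha_s$ visits the rows $x_i$ consecutively, and in state $1$ it visits every second one. This gives two facts.

* Each of $\alpha_2,\alpha_3$ forms a single path from $x_1$ to $y_q$, with the same vertex set in both states. We call it a *neutral path*.
* Colour $\alpha_1$ forms two paths. In state $0$ they go from $x_1$ to $y_{q-1}$ and from $x_q$ to $y_q$. In state $1$ they go from $x_1$ to $y_q$ and from $x_q$ to $y_{q-1}$. The union of their vertex sets is the same in both states.

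Suppose that each colour class is a union of cycles, and that the two paths of colour $\alpha_1$ lie on different cycles. Then changing the state merges these cycles, and preserves the vertex sets of all other monochromatic cycles.

For each colour $\alpha$, take one switch for each Kempe cycle of $\alpha$, and order these switches. Add the following wires of colour $\alpha$:

* from the terminal of each Kempe cycle to the vertex $x_q$ of its switch;
* from the vertex $y_q$ of each switch to the vertex $x_1$ of the next;
* wires joining all neutral paths of colour $\alpha$ in series, and then leading to $x_1$ in the first switch.

**Claim 2.** *All these switches and wires can be embedded in $G$, disjointly except for the prescribed incidences. Their vertices other than terminals have mark $0$, and the arcs of each colour lie in its prescribed blocks.*

*Proof.* For family $j$ we use vertices of types $(i,j,j)$. The only exception is the vertex following a terminal, which has type $(i,j',j)$ for the appropriate $j'$. The first arc of such a wire lies in layer $j+1$ or $j+2$, and all other arcs lie in lane $j$.

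All paths will have length $O(\log n)$, so each switch has $O(\log^2n)$ vertices. There are $O(kn/\log^3n)$ switches, so we use $o(n)$ vertices in total. It suffices to show that we can repeatedly join two given vertices by a new path with prescribed directions and compatible types, of any length between $2\log_2n+5$ and $C\log n$.

A *port* $p$ consists of a line and a type occurring on the opposite side of its block. Let $\mathcal N(p)$ be the set of neighbours of the line that have this type and mark $0$. Thus $|\mathcal N(p)|\ge\eta k/(2h)$. Put $m=\lceil\sqrt\varepsilon\,n\rceil$.

Every set $\mathcal X$ of at most $2m$ ports satisfies $|\mathcal N(\mathcal X)|\ge20|\mathcal X|$. Indeed, at least $|\mathcal X|/(2h^3)$ of the ports have the same direction and type. If the inequality failed, (2.1) applied to these ports would give $\eta\le C\sqrt\varepsilon$.

We maintain a set $S$ of at most $10m$ used vertices. Each is the *child* of a port $p$ and belongs to $\mathcal N(p)$. Writing $\operatorname{ch}(p)$ for the number of children of $p$, we maintain
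$$|\mathcal N(\mathcal X)\setminus S|\ge\sum_{p\in\mathcal X}(8-\operatorname{ch}(p))\qquad\text{whenever }|\mathcal X|\le2m.\tag{4.1}$$
Deleting a child preserves (4.1).

We can also add a child to any port $p$ with $\operatorname{ch}(p)<8$. Call $\mathcal X$ tight if equality holds in (4.1). Tight sets have size less than $m$, and by submodularity they are closed under union. Let $\mathcal X^*$ be the union of the tight sets not containing $p$. Applying (4.1) to $\mathcal X^*\cup\{p\}$ gives a vertex of $\mathcal N(p)$ outside $S\cup\mathcal N(\mathcal X^*)$. Adding this vertex preserves (4.1).

To join two vertices, grow a tree from each, following its half of the prescribed path. Let each tree branch into two at each of its last $\lceil\log_2m\rceil$ levels. The trees have at most $9m$ vertices together. Their leaves form sets of size at least $m$ on opposite sides of a block, so (2.1) gives an arc between them. Keep the resulting path, and delete the rest of the trees leaf by leaf.

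The two initial rows of a switch are obtained as children of unused ports. No vertex has more than six permanent incident arcs, so no port needs more than eight children. ∎

We reserve these arcs and put every switch in state $0$. They are disjoint from the Kempe cycles, since each has an end marked $0$. Let $X_\alpha$ be the set of tails of the arcs of colour $\alpha$ in switches and wires. This set does not depend on the states, and it contains the terminals of the Kempe cycles of $\alpha$.

### 4.3 Completing the prescribed blocks

Consider in turn each colour $\alpha$, of family $j$ say, and each block prescribed for it. Let $Y$ and $Y'$ be the rows and columns not covered by its Kempe cycles or its switch and wire arcs. Then $|Y|=|Y'|$. Each of these sets contains three full mark classes, apart from terminals. So every line has at least $k/5$ neighbours in the opposite set, and $|Y|\ge N/5$.

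We match $Y$ to $Y'$ by unreserved arcs, called the *completion arcs* of $\alpha$. We impose one restriction: no completion arc joins two vertices that both have their row and their column in lane $j$. Altogether, at most $k/10^4$ arcs at each line are unavailable.

If no such matching exists, Hall's theorem gives $S\subseteq Y$ and $S'\subseteq Y'$ with $|S|+|S'|>|Y|$ and no available arc between them. By symmetry assume $|S|\le|S'|$, so that $|S'|>N/10$. Then (2.1) forces $|S|\le200\varepsilon^2N$. But $S$ sends at least $k|S|/6$ arcs into $Y'\setminus S'$, which has size less than $|S|$. This contradicts (2.1).

We reserve the completion arcs. The arcs still unreserved are called *free*. In each block they form a $k'$-regular $(k',10^{-4})$-expander, where $k'\ge k-5k/h$ is the number of colours for which the block is not prescribed.

### 4.4 Colouring the free arcs

Choose a power of two $t$ such that $K=k/t$ lies between $\eta^{-1/(10^4h)}$ and twice this number. Put
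$$g=\left\lfloor\frac{\log n}{10\log K}\right\rfloor,\qquad\ell_0=\lfloor g/2\rfloor.$$
In each block, distribute the $k'$ remaining colours as evenly as possible among $t$ pieces. We shall partition the free arcs into regular pieces of the corresponding degrees. König's theorem then splits each piece into one perfect matching for each of its colours.

Let $U_\alpha$ be the digraph formed by all arcs of the Kempe cycles of $\alpha$, its completion arcs, and the pieces to which it is assigned. The *cells* of $\alpha$ are the row sets of its Kempe cycles, together with all other vertices as singletons. Every cell is thin.

**Claim 3.** *The pieces can be chosen so that, for every colour $\alpha$:*

*(i) no directed walk in $U_\alpha$ of length between $1$ and $g$ begins and ends in the same cell;*

*(ii) every directed walk in $U_\alpha$ of length $\ell_0$ has at least $\ell_0/(10h)$ Kempe arcs.*

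*Proof.* It suffices to exclude directed paths and cycles violating (i), and directed paths violating (ii). Fix $\alpha$ in family $j$. A *candidate* is a directed path or cycle made of Kempe arcs of $\alpha$, completion arcs of $\alpha$, and free arcs in blocks not prescribed for $\alpha$.

Each violating candidate defines a conflict, consisting of its free arcs labelled with the pieces assigned to $\alpha$. Give free arcs weight $K^3/k$ and other arcs weight $1$. We verify (3.1) with $D=k$.

*Any eleven consecutive arcs of a candidate include a free arc.* Indeed, at most six consecutive arcs lie in layers $j,j+1,j+2$. Three consecutive non-free arcs outside these layers would all lie in lane $j$, and the middle one would violate the restriction in Section 4.3.

Let $F$ be the matrix of the Kempe and completion arcs of $\alpha$, so that $F$ has line sums at most $2$. Let $P=A_G/k$. The weights of candidates of length $\ell$ are bounded by $K^{3\ell}$ times the entries of products of $\ell$ factors $F$ or $P$.

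Write $P=\bar P+R$, where $\bar P$ is doubly stochastic and constant on each block. Then $\bar P$ has entries at most $C/n$, while $R$ has norm at most $\varepsilon$ and absolute line sums at most $2$. Let $\Pi$ be a product of length $\ell$ with $s$ factors $P$. Replacing these factors by $R$ one at a time gives
$$\Pi=\Pi'+\Pi'',\qquad\|\Pi'\|\le2^\ell\varepsilon^s,\qquad\max_{u,v}|\Pi''(u,v)|\le C^\ell/n.\tag{4.2}$$
The row of $\Pi$ indexed by $u$ is supported in the ball of radius $\ell$ about $u$. So for every cell $Z$, thinness gives
$$\sum_{z\in Z}\Pi(u,z)\le C^\ell(\varepsilon^s+1/n)\log^2k.\tag{4.3}$$
The same bound holds for $\Pi^{\top}$.

**Violations of (i).** A candidate returning to its initial cell passes through all layers, so its length $\ell$ is at least $h$. Fix a free arc $e$ on it. The longer of the two parts before and after $e$ has at least $\ell/30$ free arcs. The choices for the shorter part have total weight at most $(2K^3)^\ell$, and each choice determines the cell. Apply (4.3) to the longer part. The total weight, excluding the factor for $e$, is at most
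$$\sum_{\ell=h}^{g}\ell\,(CK^3)^\ell(\varepsilon^{\ell/30}+1/n)\log^2k\le K^{-5}.$$

**Violations of (ii).** Call a vertex *middle* if its column is in layer $j$ and its row is in layer $j+1$. Let $W$ be the set of middle vertices on no Kempe cycle of $\alpha$. By Claim 1, $|W|\le C\eta n$.

Consecutive middle vertices on a candidate are between $h$ and $2h$ arcs apart. Each interior middle vertex outside $W$ accounts for a different Kempe arc. So a violating path has at least $\ell_0/(4h)$ segments between consecutive middle vertices with both ends in $W$.

Each such segment contains a free arc. By (4.2), the corresponding product, restricted to $W\times W$, has norm at most $C\eta$. Summing over the products and the positions of these segments, the total weight of all violating paths is at most
$$n\,(CK^3)^{\ell_0}(C\eta)^{\ell_0/(4h)}\le n\,K^{-1000\ell_0}\le1/n.$$
Omitting the factor for one arc multiplies this by at most $k$.

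Each piece of a block serves at most $K+1$ colours. Hence (3.1) holds, and Lemma 3.1 gives the claim. ∎

Fix these pieces and colour them by König's theorem. Now only the Kempe cycles are uncoloured. However we colour them properly with their pairs, each colour class is a spanning union of directed cycles.

### 4.5 Flipping the Kempe cycles

**Claim 4.** *The Kempe cycles can be coloured so that, for every $\alpha$, each cycle of colour $\alpha$ meets $X_\alpha$.*

*Proof.* Colour each Kempe cycle according to an independent fair coin. Fix $\alpha$. Let $Q$ have entry $1/2$ on every Kempe arc of $\alpha$, entry $1$ on every other arc of colour $\alpha$, and entry $0$ elsewhere. Then $Q$ is doubly stochastic.

Let $Q_0$ be the principal submatrix of $Q$ on $V(G)\setminus X_\alpha$. It is supported on $U_\alpha$. The *weight* of a walk now means the product of its entries in $Q_0$. We need two estimates.

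**Spreading.** There is $\delta=\delta(k)>0$ such that
$$Q_0^s(u,v)\le n^{-\delta}\qquad\text{for all }u,v\text{ and all }s\ge\ell_0.\tag{4.4}$$
To see this, split the first $\ell_0$ steps into $O_k(1)$ windows shorter than $g_0/2$. By Claim 3(ii), every walk has $\Omega_k(\log n)$ Kempe arcs in some window. By the girth, the part of a walk in a window is determined by its ends. So the matrix of weights of such parts has entries at most $n^{-\Omega_k(1)}$. Multiplication by $Q_0$ on either side preserves this bound. Summing over the windows gives (4.4).

**Absorption.** For $L=\lceil\log^{16}n\rceil$,
$$\mathbf 1^{\top}Q_0^L\mathbf 1\le1/n.\tag{4.5}$$
From any vertex, follow arcs of colour $\alpha$ until reaching $X_\alpha$ or a row of a Kempe cycle of $\alpha$. By Claim 3(ii) this takes at most $\ell_0$ steps. The non-Kempe arcs of colour $\alpha$ have distinct heads, so each possible endpoint is reached along a single maximal path.

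Group each Kempe cycle with the paths ending at its rows, and take each path ending in $X_\alpha$ by itself. These groups are connected and arc-disjoint, and they cover $V(G)\setminus X_\alpha$. Each has at most $\log^7n$ vertices and arcs. Each meets $X_\alpha$, because every Kempe cycle has a terminal.

For $f$ vanishing on $X_\alpha$, the Cauchy–Schwarz inequality in each group gives
$$\|f\|^2\le\log^{14}n\sum_{Q(u,v)>0}(f(u)-f(v))^2\le4\log^{14}n\,\langle f,(I-Q_0)f\rangle.$$
For $Q_1=(I+Q_0)/2$ it follows that
$$\|Q_1f\|^2\le\tfrac12\|f\|^2+\tfrac12\langle f,Q_0f\rangle\le\Bigl(1-\frac1{8\log^{14}n}\Bigr)\|f\|^2.$$
Since $\mathbf 1^{\top}Q_0^s\mathbf 1$ is nonincreasing in $s$, we have $\mathbf 1^{\top}Q_0^L\mathbf 1\le\mathbf 1^{\top}Q_1^L\mathbf 1$. This proves (4.5).

**The local lemma.** Consider a walk $v_0\dots v_b$ of positive weight, with $b\le L$ and at most one arc on each Kempe cycle. Call it *bad* if $b=L$, or if $v_b$ is a row of a Kempe cycle that the walk has already used. The event that this walk receives colour $\alpha$ depends on at most $L$ coins, and its probability is the weight of the walk. If no such event occurs, the path of colour $\alpha$ from any vertex reaches $X_\alpha$.

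Fix a Kempe cycle $Z$. We bound the total weight of the bad walks using $Z$. Those of length $L$ contribute at most $1/n$ by (4.5).

For the others, fix $b$, an index $a<b$ with $v_a,v_b$ in one cell, and an index $i<b$ together with a row $v_i$ of $Z$. There are at most $L^3\log^6n$ choices. By Claim 3(i), $b-a>g$. Hence either $b-\max\{a,i\}\ge\ell_0$ or $i-a\ge\ell_0$.

In the first case, fix the walk up to time $\max\{a,i\}$. These choices have total weight at most $1$. The rest must end in a known cell, which by (4.4) has weight at most $n^{-\delta}\log^6n$. In the second case, fix the walk from time $i$ onwards and argue backwards in the same way.

Each coin concerns two colours. So for $\xi=1/L$ its load is at most
$$2e^2\bigl(1/n+L^3n^{-\delta}\log^{12}n\bigr)\le1/L.$$
Lemma 2.2, applied to the bad events of all colours together, proves the claim. ∎

### 4.6 Proof of Proposition 3.4

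Fix a colouring from Claim 4. As long as some switch for some colour $\alpha$ has its two $\alpha$-paths on different cycles, change its state. Each change reduces the total number of monochromatic cycles by one and preserves the conclusion of Claim 4. So the process stops.

At the end, the two $\alpha$-paths of each switch for $\alpha$ lie on one cycle. Consecutive switches are joined by wires, so all these paths lie on the same cycle. By the wiring in Section 4.2, every cycle of colour $\alpha$ that meets $X_\alpha$ contains one of these paths. Every cycle of colour $\alpha$ meets $X_\alpha$, so there is only one. Thus each of the $k$ colour classes is a Hamilton cycle. ∎

## 5 From digraphs to graphs and the Laplacian eigenratio

Suppose that the adjacency matrix of a graph is a $(k,\varepsilon)$-expander, with $k$ large and $\varepsilon$ small. Orient its edges independently and uniformly. By Lemma 2.3, some orientation is a $(k/2,\varepsilon+3k^{-0.1})$-expander in which each outdegree is within $k^{0.6}$ of half the degree. We call such an orientation *good*.

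*Proof of Theorem 1.2.* As in Section 3.3, $d$ is large. If $d$ is odd, then $n$ is even, and $G$ has a perfect matching because $d-\lambda\ge2$ [18, Theorem 4.3]. Removing it increases $\lambda$ by at most $1$. So assume that $d$ is even.

Take a good orientation, and let $f(v)$ be the outdegree of $v$ minus $d/2$. Then $\sum_vf(v)=0$. Put $\beta=\lceil10d^{0.6}\rceil$. By Lemma 2.4(a), there is a subdigraph with outdegrees $\beta+f(v)$ and indegrees $\beta$. Reversing it makes the orientation $d/2$-regular, and changes $O(d^{0.6})$ entries in each line. Theorem 1.1 applies to the resulting digraph. ∎

*Proof of Theorem 1.3.* For complete graphs this is Walecki's theorem. Otherwise, Fiedler's inequality [10] and the standard bound $\lambda_n\ge\Delta+1$ give
$$\lambda_2\le\delta(G)\le\Delta(G)\le\lambda_n-1.$$
Put $k=\lambda_n$. Then $k\ge1/(1-c)$, and all degrees lie in $[ck,k]$. The Laplacian differs from $k(I-J/n)$ by at most $(1-c)k$ in norm. Hence $A_G$ is a $(k,2(1-c))$-expander.

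A good orientation is a $(k/2,\varepsilon')$-expander with $\varepsilon'=2(1-c)+3k^{-0.1}$, which is as small as we wish when $c$ is close to $1$. Put $r'=\lfloor(1-10\varepsilon')k/2\rfloor$. Apply Lemma 2.4(a), with $b$ equal to the degree of each line minus $r'$, and delete the resulting subgraph. What remains is an $r'$-regular digraph. Therefore
$$r(G)\ge2r'\ge(1-11\varepsilon')k.$$
This gives the stated lower bound on $r(G)$.

An $r(G)$-regular spanning subgraph differs from $G$ by at most $11\varepsilon'k$ edges at each vertex. It is therefore an $(n,r(G),\lambda)$-graph with $\lambda\le C\varepsilon'r(G)$. By Theorem 1.2, it decomposes into $r(G)/2$ Hamilton cycles. ∎

## 6 Concluding remarks

Our constants are very large, and we have not tried to optimize them. The assumption that $\lambda/d$ is small is used in an essential way. In Claim 3, the decay supplied by expansion must outweigh the number of choices left to König's theorem. The argument therefore does not settle the following question.

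**Problem 6.1.** *For each $\gamma>0$, is there $d_0$ such that every $(n,d,(1-\gamma)d)$-digraph with $d\ge d_0$ has a Hamilton decomposition?*

The non-Hamiltonian graph $K_{m,m+1}$ has eigenratio $m/(2m+1)$, so the constant in Theorem 1.3 is at least $1/2$. It would be interesting to find the smallest eigenratio that forces $r(G)/2$ edge-disjoint Hamilton cycles.
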